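\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{The strong automorphism group of a G-compact
$\omega$-categorical structure has no small quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\inv}{^{-1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\FF}{\mathcal{F}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a countable $\omega$-categorical structure with a G-compact
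theory. We show that every non-trivial abstract quotient of its group of
strong automorphisms contains all countable left-orderable groups. In
particular, if $M$ is G-finite, then all subgroups of finite index and all
normal subgroups of index less than $2^{\aleph_0}$ in $\Aut(M)$ are open.
No independence relation is assumed.
\end{abstract}

\section{Introduction}

The strong automorphism group $\Aut(M)^\circ$ of a countably infinite
$\omega$-categorical structure $M$ consists of the automorphisms which fix
$\acl^{\mathrm{eq}}(\emptyset)$ pointwise. The quotient
$\Aut(M)/\Aut(M)^\circ$ is a profinite Galois group, and it can be any
metrisable profinite group \cite{EH}. Through this quotient $\Aut(M)$ may
acquire normal subgroups of finite index which are not open, as in the
example of Cherlin and Hrushovski. According to a conjecture going back to
Lascar (see \cite{La91}), Galois groups over finite sets are the only
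source of non-open subgroups of countable index.

The known positive results need special properties of $M$. The small index
property holds for instance for $\omega$-stable structures and in the
presence of ample generics \cite{HHLS,KR}. The method for determining
normal subgroups which was introduced in \cite{La92,MT}, and applied by
Tent and Ziegler to the Urysohn spaces \cite{TZ1,TZ2}, needs some form of
stationary independence on $M$ or on a suitable expansion; see \cite{BSWY}
for its present scope. We here prove the conjecture for normal subgroups,
assuming only that $M$ is G-compact.

Recall that $M$ is \emph{G-compact} if there is a number $r\geq1$ such that
any two tuples with the same strong type are joined by a sequence
$x_0,\ldots,x_r$ in which consecutive tuples have the same type over some
model. (By \cite{Ne03} this agrees with the definition in \cite{CLPZ}.)
This holds if $M$ has a stationary independence relation, if its theory is
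simple \cite{KimP}, or if $\Aut(M)$ is amenable \cite{KruP}. Following
\cite{La82}, $M$ is \emph{G-finite} if each expansion of $M$ by finitely
many constants is G-compact and has a finite Galois group.

\begin{theorem}\label{t:main}
Let $M$ be $\omega$-categorical and G-compact.
\begin{enumerate}
\item Every non-trivial quotient of the abstract group $\Aut(M)^\circ$
contains a copy of every countable left-orderable group. Hence every normal
subgroup of $\Aut(M)$ of index less than $2^{\aleph_0}$ contains
$\Aut(M)^\circ$.
\item Let $L$ be a separable Hausdorff group which is locally compact or
has a basis of conjugation invariant identity neighbourhoods. Then every
abstract homomorphism $\Aut(M)^\circ\to L$ is trivial.
\end{enumerate}
\end{theorem}

No further countable groups can be added in the first part, because
$\Aut(\Q,<)$ is left-orderable. Simplicity is also too much to ask: the
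automorphism groups of homogeneous trees have $2^{2^{\aleph_0}}$ normal
subgroups \cite{DHM}. The proof shows moreover that G-compactness can be
seen inside the countable model.

\begin{theorem}\label{t:gen}
An $\omega$-categorical structure $M$ is G-compact if and only if
$\Aut(M)^\circ$ is generated, as an abstract group, by the automorphisms
which fix some elementary submodel of $M$ pointwise. In this case the
number of factors needed is bounded in terms of $r$.
\end{theorem}

We do not prove the conjecture for arbitrary subgroups of countable index.
Nor do we determine the small quotients when $M$ is not G-compact; such
structures exist by \cite{Iv}.

There are only finitely many strong types of $n$-tuples for each $n$, and
by back-and-forth they are the orbits of $\Aut(M)^\circ$. Naming them
gives an $\omega$-categorical structure with the same elementary submodels.
So from now on we assume
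\[G=\Aut(M)=\Aut(M)^\circ.\]

Topological dynamics takes the place of the independence relation. For
finite $Y\subseteq M$ the pointwise stabiliser $G_Y$ acts on the compact
spaces of types over $M$. As in \cite{Ne09}, a type is \emph{almost
periodic} if it lies in a minimal subflow.

\begin{definition}
A pair $(x,y)$ of finite tuples from $M$ is \emph{generic over $Y$} if
$\tp(y/xY)$ extends to a type over $M$ which is almost periodic for $G_Y$.
This condition is $G_Y$-invariant, hence $Y$-definable, so it makes sense
in elementary extensions. A pair of sets is generic if all pairs of finite
tuples taken from them are.

We call $\sigma\in G$ a \emph{shift} if every finite subset of $M$ lies in
some $N\preceq M$ such that $(N,\sigma^nN)$ is generic over $\emptyset$ for
some $n\geq1$.

We call $a\in G$ \emph{rich} if for all finite $D\subseteq M$ and all
finite tuples $x,y$ in an elementary extension with
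$\tp(y/M)=a\cdot\tp(x/M)$, there is $x_0$ in $M$ with
$(x,y)\equiv_D(x_0,ax_0)$.
\end{definition}

Genericity passes to subtuples, and both classes of automorphisms are
closed under conjugation. Richness is a form of existential closedness, in
the spirit of the generic automorphisms of \cite{LS}. The main step is the
following:

\begin{proposition}\label{p:main}
Suppose that $M$ is G-compact, $a$ is rich and $\sigma$ is a shift. Then
every element of $G$ is a product of at most $k(r)$ conjugates of
$a^{\pm1}$ and $\sigma^{\pm1}$, where $k(r)$ depends only on $r$.
\end{proposition}

To apply it, we find such automorphisms inside homomorphic images of
prescribed groups. This step does not use G-compactness.

\begin{lemma}\label{l:exist}
\begin{enumerate}
\item There is a homomorphism $\rho\colon\Aut(\Q,<)\to G$ which maps the
translation $q\mapsto q+1$ to a shift, and which maps each element fixing a
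rational to an automorphism fixing an elementary submodel pointwise.
\item Let $\Lambda$ be a countable left-orderable group and
$1\neq z\in\Lambda$. Write $z_n$ for the copy of $z$ in the $n$-th factor
of $\Lambda^\omega$. There are homomorphisms
$\rho_1,\rho_2\colon\Lambda^\omega\to G$ whose images fix a common
elementary submodel pointwise and for which all
$a_n=\rho_2(z_n)\inv\rho_1(z_n)$ are rich.
\end{enumerate}
\end{lemma}

Both statements are proved in the next section. Together they give the
first part of the main theorem.

\begin{proof}[Proof of Theorem~\ref{t:main}(1)]
We use two classical facts \cite{Hi,Gl}: the automorphisms of $(\Q,<)$ with
bounded support form a simple group, and an automorphism whose support is
unbounded in both directions normally generates $\Aut(\Q,<)$.

Let $\pi\colon G\to Q$ be surjective, and suppose that the countable
left-orderable group $\Lambda$ does not embed into $Q$. Since $\Lambda$
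acts faithfully on a bounded interval of $\Q$, it lies in a countable
simple subgroup of $\Aut(\Q,<)$. So we may assume that $\Lambda$ is simple,
and then every homomorphism $\Lambda\to Q$ is trivial. By
Lemma~\ref{l:exist}(2) the kernel of $\pi$ contains a rich automorphism.
Letting $\Lambda$ act on all intervals $(n,n+1)$ simultaneously, we see
that $\pi\rho$ is trivial, so the kernel also contains a shift. By
Proposition~\ref{p:main} we have $Q=1$.

There are $2^{\aleph_0}$ non-isomorphic finitely generated left-orderable
groups \cite{HL}. Hence every non-trivial quotient of $G$ has cardinality
$2^{\aleph_0}$.
\end{proof}

\section{Proof of the main result}

We work in a monster model $\MM$ and put $\Gamma=\Aut(\MM)$, with the
topology of pointwise convergence. We take for $\MM$ the reduct of a large
special elementary extension of $(M,g)_{g\in G}$. In this way $G$ becomes a
subgroup of $\Gamma$, and $(M,g)\preceq(\MM,g)$ for all $g\in G$. A
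\emph{model} is a countable elementary submodel of $\MM$. By
$\omega$-categoricity, a finite partial elementary map from one model to
another extends to an element of $\Gamma$ which maps the first onto the
second. Finite sets are identified with tuples enumerating them.

For finite $Y\subseteq\MM$ put
\[B_Y=\bigcup\{\Gamma_N\colon N\text{ is a model containing }Y\},
\qquad B=B_\emptyset.\]
These sets are symmetric, and $gB_Yg\inv=B_{gY}$. In particular $\Gamma_Y$
normalises $B_Y$, and
\begin{equation}\label{e:conj}
c\in B_Y^2\cdot bcb\inv\qquad\text{for all }c\in\Gamma_Y,\ b\in B_Y.
\end{equation}
Until the end of the proof of Proposition~\ref{p:main} we assume that $M$
is G-compact. This means that $B^r$ is dense in $\Gamma$.

For $h\in G$ and finite $D\subseteq M$, let $C_D(h)$ be the closure of
$\{\gamma h\gamma\inv\colon\gamma\in\Gamma_D\}$. Since
$(M,h)\preceq(\MM,h)$ and types over $D$ are isolated, $f\in\Gamma$ lies in
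$C_D(h)$ if and only if for each finite tuple $x$ we have
\begin{equation}\label{e:class}
(x,fx)\equiv_D(x_0,hx_0)\quad\text{for some }x_0\text{ in }M.
\end{equation}
In particular $h\Gamma_M\subseteq C_D(h)$ if $h$ is rich.

Our aim is to show that a bounded product of sets $C_D(h)$ is somewhere
dense. The rich factors will supply a translate of $B_Y^R$ for some finite
$Y$. This is not enough by itself, since nothing is assumed about the
Galois group or the Lascar distance over $Y$. The shifts will supply the
rest.

Call a finite set $Z$ an \emph{$m$-net over $Y$} if every set with at most
$m$ elements is mapped into $Z$ by some element of $B_Y$.

\begin{lemma}\label{l:net}
For all finite $Y$ and all $m$ there is an $m$-net over $Y$ whose size is
bounded in terms of $m$ and $|Y|$.
\end{lemma}

\begin{proof}
The relation $y\in B_Yx$ on $m$-tuples is symmetric and
$\Gamma_Y$-invariant, hence definable. Pairwise unrelated tuples have
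different types over any model containing $Y$, so by compactness every
family of pairwise unrelated tuples is finite. The entries of a maximal
such family form an $m$-net. The bound exists because there are only
finitely many possibilities for the type of $Y$.
\end{proof}

Hanson \cite{Ha} studied pairs of sets whose stabilisers generate all
Lascar strong automorphisms. We need a version with an absolute bound on
the number of factors. The last step of the argument is the usual one for
thick formulas \cite{Zi}. Almost periodic types were used to bound Lascar
distances in \cite{KPR}.

\begin{lemma}\label{l:two}
Let $Y\subseteq M$ be finite, $N\supseteq Y$ a model and $\tau\in\Gamma_Y$.
If $(N,\tau N)$ is generic over $Y$, then for all $R\geq1$
\[B_Y^R\subseteq(\Gamma_N\Gamma_{\tau N})^{4R}\,\Gamma_N.\]
For $N=M$ such a $\tau$ exists.
\end{lemma}

\begin{proof}
It suffices to treat $R=1$. Fix a finite tuple $x$ from $N$, and define a
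directed graph on the orbit $\Gamma_Yx$ by putting $u\to v$ if
$(u,v)\equiv_Y(x,\tau x)$. By genericity there is a minimal $G_Y$-flow $K$
of types over $M$ such that the open sets
\[U_u=\{p(v)\in K\colon p(v)\vdash u\to v\},\]
for vertices $u$ in $M$, are non-empty. They are permuted by $G_Y$, so
finitely many of them, say $U_{u_1},\ldots,U_{u_s}$, cover $K$. Thus every
vertex in $M$ has a common out-neighbour with some $u_i$. As
$M\preceq\MM$, the same is true for all vertices.

Write $u\approx u'$ if there is a path
$u\to\cdot\leftarrow\cdot\to\cdot\leftarrow u'$. Among any $s+1$ vertices
two are related by $\approx$. Hence any two members of an infinite
$Y$-indiscernible sequence of vertices are related.

Now let $b$ fix a model $N'\supseteq Y$ pointwise. Let $v_0,v_1,\ldots$ be
a Morley sequence over $N'\cup x\cup bx$ in a global coheir of
$\tp(x/N')=\tp(bx/N')$. Both $x,v_0,v_1,\ldots$ and $bx,v_0,v_1,\ldots$ are
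indiscernible over $N'$, so $x\approx v_0\approx bx$. This is an
alternating path of length $8$. By compactness there is such a path also
when $x$ is replaced by an enumeration $\bar n$ of $N$. So there are
$g_0=1,g_1,\ldots,g_8=b$ in $\Gamma$ with
\[(g_i\bar n,g_j\bar n)\equiv(\bar n,\tau\bar n)\qquad
\text{for even $i$ and }|i-j|=1.\]
For these $i,j$ we have $g_i\inv g_j\in\Gamma_N\tau\Gamma_N$. Multiplying,
we obtain $b\in(\Gamma_N\tau\Gamma_N\tau\inv)^4\Gamma_N$, as required.

Finally, let $\bar n$ enumerate $M$. The extensions of $\tp(\bar n/Y)$ to
$M$ form a $G_Y$-flow. Choose $\tau\in\Gamma_Y$ such that
$\tp(\tau\bar n/M)$ lies in a minimal subflow. Its restrictions to finitely
many variables are again almost periodic, so $(M,\tau M)$ is generic over
$Y$.
\end{proof}

\begin{lemma}\label{l:rich}
Let $k=8R+1$, let $h_1,\ldots,h_k\in G$ be rich and let $D\subseteq M$ be
finite. Then there are a finite $Y\subseteq M$ and $w\in\Gamma$ with
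\[wB_Y^R\subseteq C_D(h_k)\cdots C_D(h_1).\]
\end{lemma}

\begin{proof}
Choose $Y$ such that $Y_i=h_i\cdots h_1Y$ contains $D$ for
$i=0,\ldots,k$. By Lemma~\ref{l:two} there are models $N_1,\ldots,N_k$
containing $Y$ with $B_Y^R\subseteq\Gamma_{N_k}\cdots\Gamma_{N_1}$.

Starting from $t_0=w_0=1$, we define $t_i\in\Gamma_D$ and $w_i\in\Gamma$
with $w_iY=t_iY_i$. The model $w_{i-1}N_i$ contains
$w_{i-1}Y=t_{i-1}Y_{i-1}$. So there is some $t_i$ which agrees with
$t_{i-1}$ on $Y_{i-1}$ and maps $M$ onto $w_{i-1}N_i$. It fixes $D$ because
$D\subseteq Y_{i-1}$. Put $w_i=t_ih_it_i\inv w_{i-1}$. Then $w_iY=t_iY_i$,
and since $h_i$ is rich,
\[w_i\Gamma_{N_i}w_{i-1}\inv=t_i\,h_i\Gamma_M\,t_i\inv\subseteq C_D(h_i).\]
The product of these sets is $w_k\Gamma_{N_k}\cdots\Gamma_{N_1}$, so we may
take $w=w_k$.
\end{proof}

We turn to shifts. Say that $c\in\Gamma_Y$ is \emph{$m$-small over $Y$} if
there is some $Y'\equiv Y$ such that $c\in B_{Y'}^2$ and $c$ fixes an
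$m$-net over $YY'$ pointwise. Such an element need not lie in any power of
$B_Y$. However, when it stands next to a shift, it can be conjugated at
bounded cost until $Y'$ is moved to $Y$.

\begin{lemma}\label{l:absorb}
Let $h$ be a shift and let $Y\subseteq D\subseteq M$ be finite. There is an
$m$ such that, whenever $c$ is $m$-small over $Y$,
\[ch\in B_Y^{16r+6}\cdot\gamma h\gamma\inv
\qquad\text{for some }\gamma\in\Gamma_D.\]
\end{lemma}

\begin{proof}
Say that $c$ can be replaced by $c'$ at cost $j$ if
$ch\in B_Y^j\cdot\gamma(c'h)\gamma\inv$ for some $\gamma\in\Gamma_D$. Since
$\Gamma_D$ normalises $B_Y$, replacements can be composed, and their costs
add. We have to replace $c$ by $1$ at cost $16r+6$.

Choose a model $N\supseteq Y$ and $\tau=h^n$ such that $(N,\tau N)$ is
generic over $\emptyset$, and put $E=\bigcup_{|i|\leq n}h^iD$. There are
two basic moves.
\begin{enumerate}
\item[(i)] If $c\in\Gamma_Y$ and $b\in B_Y$, then $c$ can be replaced by
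$bcb\inv$ at cost $2$. This is \eqref{e:conj}. It applies in particular to
$b\in\Gamma_N$.
\item[(ii)] If $c\in\Gamma_E$, then $c$ can be replaced by
$\tau c\tau\inv$ or by $\tau\inv c\tau$ at cost $0$. Indeed,
$c_i=h^ich^{-i}$ fixes $D$ for $|i|\leq n$, and
$c_ih=c_i(c_{i+1}h)c_i\inv$.
\end{enumerate}

Put $\ell=16r+1$ and $m=\ell|E|$. Let $c$ be $m$-small over $Y$, as
witnessed by $Y'$. Some $f\in B^r$ maps $Y'$ to $Y$. By Lemma~\ref{l:two},
applied over $\emptyset$, we can write $f=s_\ell\cdots s_1$, where $8r+1$
of the factors lie in $\Gamma_N$ and the others are $\tau^{\pm1}$. The set
\[X=\bigcup_{0\leq j<\ell}(s_j\cdots s_1)\inv E\]
has at most $m$ elements. So some $b\in B_{YY'}$ maps it into a set fixed
pointwise by $c$. Then $c'=b\inv cb$ fixes $X$ and lies in $B_{Y'}^2$, and
by (i) we can replace $c$ by $c'$ at cost $2$.

For each $j<\ell$ the element $(s_j\cdots s_1)c'(s_j\cdots s_1)\inv$ fixes
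$E$, so it can be conjugated by $s_{j+1}$ using (i) or (ii). Hence $c'$ can
be replaced by $fc'f\inv$ at cost $2(8r+1)$. Finally
$fc'f\inv\in B_Y^2$ can be replaced by $1$ at cost $2$.
\end{proof}

\begin{lemma}\label{l:small}
Let $Y$ be finite and let $S$ be the set of elements which are $m$-small
over $Y$. Then $B_Y^2S^r$ is somewhere dense in $\Gamma$.
\end{lemma}

\begin{proof}
The products $g=b_r\cdots b_1\in\Gamma_Y$ with $b_j\in B$ are dense in the
open subgroup $\Gamma_Y$. Given such a product, put $Y_j=b_j\cdots b_1Y$.
Choose $Y_j'\equiv Y$ inside a model fixed by $b_j$, so that
$b_j\in B_{Y_j'}$. Choose an $m$-net $Z_j$ over $Y_{j-1}Y_j'$ and put
$x_j=(Y_{j-1},Y_j',Z_j)$. We call
\[\kappa=(x_1,b_1x_1,\ldots,x_r,b_rx_r)\]
a \emph{record} of the product. By Lemma~\ref{l:net} we can list all the
nets as tuples of one fixed length, so all records have the same length.
Let $F_\kappa$ be the set of those $g\in\Gamma_Y$ which have a
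factorisation with record $\kappa$.

If $g\in F_\kappa$ and $v\in B_Y$, then $vgv\inv\in F_{v\kappa}$, and so
$g\in B_Y^2F_{v\kappa}$ by \eqref{e:conj}. By Lemma~\ref{l:net} we can
choose $v$ such that $v\kappa$ belongs to a fixed finite set. Thus the
union of finitely many sets $B_Y^2F_\kappa$ is dense in $\Gamma_Y$, and one
of them is somewhere dense.

For this $\kappa$ fix one product $d_r\cdots d_1$ with record $\kappa$, and
put $e_j=d_j\cdots d_1$. Let $b_r\cdots b_1$ be any product with the same
record. Then $d_j\inv b_j$ fixes $x_j$ and lies in $B_{Y_j'}^2$, so it is
$m$-small over $Y_{j-1}=e_{j-1}Y$. Hence
$c_j=e_{j-1}\inv d_j\inv b_je_{j-1}$ lies in $S$, and
\[b_r\cdots b_1=e_rc_r\cdots c_1.\]
As $e_r$ fixes $Y$, this gives $B_Y^2F_\kappa\subseteq e_rB_Y^2S^r$.
\end{proof}

\begin{lemma}\label{l:shifts}
Put $R=r(16r+6)+2$. If $h_1,\ldots,h_r$ are shifts and $Y,D\subseteq M$ are
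finite, then $B_Y^R\,C_D(h_1)\cdots C_D(h_r)$ is somewhere dense in
$\Gamma$.
\end{lemma}

\begin{proof}
Put $w_j=h_1\cdots h_j$ and $Y_j=w_j\inv Y$. We may enlarge $D$ so that it
contains $Y_0,\ldots,Y_r$. Choose $m$ large enough for
Lemma~\ref{l:absorb} to apply to each $h_j$ with $Y_{j-1}\subseteq D$, and
let $S$ be as in Lemma~\ref{l:small}. For $c_1,\ldots,c_r\in S$ we have
\[c_1\cdots c_rw_r=(c_1'h_1)\cdots(c_r'h_r),\]
where $c_j'=w_{j-1}\inv c_jw_{j-1}$ is $m$-small over $Y_{j-1}$. So
$c_j'h_j\in B_{Y_{j-1}}^{16r+6}f_j$ for a $\Gamma_D$-conjugate $f_j$ of
$h_j$. Like $h_j$, the automorphism $f_j$ maps $Y_j$ to $Y_{j-1}$.
Therefore $f_1\cdots f_{j-1}B_{Y_{j-1}}=B_Yf_1\cdots f_{j-1}$, and we
obtain
\[B_Y^2S^rw_r\subseteq B_Y^R\,C_D(h_1)\cdots C_D(h_r).\]
The left hand side is somewhere dense by Lemma~\ref{l:small}.
\end{proof}

We now return to the countable model and finish with the category argument
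of \cite{La92,MT,TZ1}.

\begin{proof}[Proof of Proposition~\ref{p:main}]
Let $R$ be as in Lemma~\ref{l:shifts} and $s=r+8R+1$. Put $g_i=\sigma$ for
$1\leq i\leq r$ and $g_i=a$ for $r<i\leq s$. Consider the continuous map
\[\Phi\colon G^s\to G,\qquad
\Phi(e_1,\ldots,e_s)=(e_sg_se_s\inv)\cdots(e_1g_1e_1\inv).\]
We claim that the image of each basic open set
$U=G_De_1\times\cdots\times G_De_s$ is somewhere dense in $G$.

Put $h_i=e_ig_ie_i\inv$. By Lemmas~\ref{l:rich} and~\ref{l:shifts}, the
closure of $P=C_D(h_s)\cdots C_D(h_1)$ contains all extensions of some
finite elementary map $\phi$. Since $P$ is invariant under conjugation by
$\Gamma_D$, we may assume that the domain and range of $\phi$ lie in $M$.
Let $g\in G$ extend $\phi$ and let $x$ be a finite tuple from $M$. There
are $f_i\in C_D(h_i)$ with $f_s\cdots f_1x=gx$. Put $x_i=f_i\cdots f_1x$.
After conjugating by an automorphism which fixes $D$, $x$ and $gx$, we may
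assume that all $x_i$ lie in $M$. By \eqref{e:class} and the homogeneity of
$M$, there are $\gamma_i\in G_D$ with
$\gamma_ih_i\gamma_i\inv x_{i-1}=x_i$. So an element of $\Phi(U)$ agrees
with $g$ on $x$. This proves the claim.

It follows that preimages of nowhere dense sets under $\Phi$ are nowhere
dense. Hence the analytic set $X=\Phi(G^s)$ is not meagre. By Pettis'
theorem \cite[9.9]{Ke}, $XX\inv$ contains $G_A$ for some finite $A$. Being
conjugation invariant, it contains all conjugates of $G_A$.

Choose a model $N\supseteq A$ and a power $\tau$ of $\sigma$ such that
$(N,\tau N)$ is generic. Let $g\in G$. Since $gA\in B^rA$,
Lemma~\ref{l:two} gives an alternating path of length $8r$ from $A$ to $gA$
whose edges have the type of $(A,\tau A)$. Such a path then exists in $M$.
As in the proof of Lemma~\ref{l:two} we conclude
\[g\in(G_AG_{\tau A})^{4r}G_A\subseteq(XX\inv)^{8r+1}.\]
So we may take $k(r)=2s(8r+1)$.
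\end{proof}

It remains to construct shifts and rich automorphisms. For shifts we use an
Ehrenfeucht--Mostowski model with equivariant Skolem functions. Ordinary
Skolem functions would produce a submodel of fixed points. The result is
related to the total Morley sequences of \cite{Ha}.

\begin{proof}[Proof of Lemma~\ref{l:exist}(1)]
For $n\geq1$ call $f\colon G^n\to M$ equivariant if
$f(gg_1,\ldots,gg_n)=gf(g_1,\ldots,g_n)$ for all $g\in G$. The values of
such a function at the tuples with $g_1=1$ can be prescribed arbitrarily.
So there is a countable family $\FF$ of equivariant functions which
contains a unary function, is closed under inserting dummy variables, and
contains for each formula $\phi$ and each tuple $\bar f$ of $n$-ary members
an $n$-ary $f$ with
\[M\models\exists y\,\phi(\bar f(\bar g),y)\rightarrow
\phi(\bar f(\bar g),f(\bar g))\qquad\text{for all }\bar g\in G^n.\]
Consider the two-sorted structure $(M,G,\FF)$. The \emph{hull} of a
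sequence in the second sort is the set of values of the functions in $\FF$
at its finite subsequences. Call a sequence \emph{good} if the hulls of any
initial segment and of the complementary final segment form a generic pair
over $\emptyset$. This is a set of first-order conditions on the finite
subsequences.

We show that these conditions are finitely satisfiable. Fix a finite
$\FF_0\subseteq\FF$ and a length $\ell$. Let $\UU$ be an ultrafilter in a
minimal left ideal of $\beta G$, where $G$ is taken discrete. Then
$\lim_{k\to\UU}kp$ is almost periodic for every point $p$ of a $G$-flow.
For $k_1,\ldots,k_\ell\in G$ put $g_i=k_1\cdots k_i$. Given $s<\ell$, let
$x$ and $y$ list the values of $\FF_0$ on the subsequences of
$g_1,\ldots,g_s$ and of $g_{s+1},\ldots,g_\ell$, respectively. Then
\[(x,y)\equiv(x',k_{s+1}y'),\qquad\text{where }
x'=g_s\inv x,\quad y'=g_{s+1}\inv y.\]
Here $x'$ depends only on $k_1,\ldots,k_s$, and by equivariance $y'$
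depends only on $k_{s+2},\ldots,k_\ell$. Put
$p=\lim_{k_{s+2}\to\UU}\cdots\lim_{k_\ell\to\UU}\tp(y'/M)$. The type
\[\lim_{k_{s+1}\to\UU}\cdots\lim_{k_\ell\to\UU}\tp(k_{s+1}y'/M)
=\lim_{k\to\UU}kp\]
is almost periodic, and its restriction to $x'$ is isolated. So $(x,y)$ is
generic for almost all $(k_1,\ldots,k_\ell)$ with respect to the Fubini
power of $\UU$ in which $k_1$ is quantified outermost. In particular some
$(k_1,\ldots,k_\ell)$ works for all $s$ at once.

By compactness and Ramsey's theorem, an elementary extension of $(M,G,\FF)$
contains a good indiscernible sequence $(g_q)_{q\in\Q}$. For non-empty
$F\subseteq\Q$ the hull $N_F$ of $(g_q)_{q\in F}$ is an elementary submodel
of the first sort, by Tarski's test. We identify $N_\Q$ with $M$. By
indiscernibility,
\[\rho(\alpha)f(g_{q_1},\ldots,g_{q_n})
=f(g_{\alpha q_1},\ldots,g_{\alpha q_n})\]
defines an action of $\Aut(\Q,<)$ on $M$ by automorphisms. The stabiliser
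of $q$ fixes $N_{\{q\}}$ pointwise. Every finite subset of $M$ lies in
$N_F$ for some finite $F$, and $(N_F,N_{F+n})$ is generic as soon as
$F<F+n$. So the translation acts as a shift.
\end{proof}

Rich automorphisms are obtained by extending actions step by step, using
Gaifman's iterated ultrapowers (see \cite[Section 6.5]{CK}).

\begin{lemma}\label{l:extend}
Let a countable left-orderable group $\Lambda$ act on a model $N$, and let
$1\neq z\in\Lambda$. Let $u,v$ be countable tuples such that
$\tp(v/N)=z\cdot\tp(u/N)$ and $\tp(v/Nu)$ is finitely satisfiable in $N$.
Then the action extends to an action on a model containing $u$ and $v$ in
which $zu=v$.
\end{lemma}

\begin{proof}
Fix a left-invariant order with $1<z$. Let $I$ be the set of tuples from
$N$ of the same length as $v$, and let $\VV$ be an ultrafilter on $I$ with
$\tp(v/Nu)=\lim_{i\to\VV}\tp(i/Nu)$. Consider the functions
$I^\Lambda\to N$ which depend on finitely many coordinates. Declare a
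formula to be true of functions depending on the coordinates
$\lambda_1<\cdots<\lambda_n$ if it is true of their values for $\VV$-almost
all $i_{\lambda_n}$, \ldots, for $\VV$-almost all $i_{\lambda_1}$, with the
quantifiers in this order. Modulo the resulting equality this is an
elementary extension $N^*$ of $N$. Since the order is left-invariant,
\[(\mu f)\bigl((i_\lambda)_\lambda\bigr)
=\mu\bigl(f((i_{\mu\lambda})_\lambda)\bigr)\]
extends the action of $\Lambda$ to an action on $N^*$ by automorphisms.

Let $u'$ and $v'$ be the tuples in $N^*$ given by the functions $z\inv i_1$
and $i_z$. Then $zu'=v'$. We have
$\lim_{i\to\VV}\tp(z\inv i/N)=\tp(u/N)$. So a formula $\phi(u',v')$ over
$N$ holds if and only if $\phi(u,i)$ holds for $\VV$-almost all $i$, that
is, if and only if $\phi(u,v)$ holds. Now take a countable invariant
elementary submodel of $N^*$ containing $Nu'v'$, and embed it into $\MM$
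over $N$ so that $u'v'$ goes to $uv$.
\end{proof}

For every $u$ a suitable $v$ exists, since types over models have coheirs.
So an action can always be extended to a model containing a given countable
set.

\begin{proof}[Proof of Lemma~\ref{l:exist}(2)]
We build a chain of models $N_0\subseteq N_1\subseteq\cdots$ with
compatible actions $\rho_1,\rho_2$ of $\Lambda^\omega$. On $N_t$ both
actions factor through the projection to the left-orderable group
$\Lambda^t$, so they are trivial on $N_0$. At stage $t$ we treat a triple
$(n,D,q)$, where $n\leq t$, $D\subseteq N_t$ is finite, and $q$ is a type
over $D$ of a pair of finite tuples. We arrange that every such triple is
treated at some stage.

Suppose that $q$ has a realisation $(x,y)$ with
$\tp(y/N_t)=a_n\cdot\tp(x/N_t)$. This means
\[\rho_1(z_n)\cdot\tp(x/N_t)=\rho_2(z_n)\cdot\tp(y/N_t).\]
Let $v$ realise a coheir of this type over $N_txy$. By
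Lemma~\ref{l:extend}, applied to $\Lambda^{t+1}$, we can extend the two
actions so that $\rho_1(z_n)x=v=\rho_2(z_n)y$. Extending them alternately
$\omega$ times, we arrive at a common model $N_{t+1}$, in which $a_nx=y$.
If $q$ has no such realisation, put $N_{t+1}=N_t$.

Identify the union of the chain with $M$. Suppose that
$\tp(y/M)=a_n\cdot\tp(x/M)$ and that $D\subseteq M$ is finite. The same
equation holds over each $N_t$. So when $(n,D,\tp(xy/D))$ was treated, a
pair $(x_0,a_nx_0)\equiv_D(x,y)$ was added. Thus $a_n$ is rich.
\end{proof}

This completes the proof of Theorem~\ref{t:main}(1).

\begin{proof}[Proof of Theorem~\ref{t:gen}]
Let $P$ be the set of elements of $G$ which fix an elementary submodel of
$M$ pointwise. A translation of $\Q$ is a product of two automorphisms each
of which fixes a rational. So by Lemma~\ref{l:exist}, $P$ contains a rich
automorphism and $P^2$ contains a shift. If $M$ is G-compact,
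Proposition~\ref{p:main} gives $G=P^{2k(r)}$.

Conversely, assume $G=\bigcup_nP^n$. By Baire's theorem the closure of some
$P^n$ contains $G_A$ for a finite set $A$. By $\omega$-categoricity
$G=G_AFG_A$ for a finite set $F$, say $F\subseteq P^m$. Then $P^{2n+m}$ is
dense in $G$, so $M$ is G-compact with $r=2n+m$.
\end{proof}

For topological targets we also need the diagonal argument of
\cite{DNT,RS}, in the following form.

\begin{lemma}\label{l:diag}
Let $H$ be a group, and let $W\subseteq H^\omega$ be a symmetric set
countably many of whose left translates $g_jW$ cover $H^\omega$. Then for
some $n$ all commutators of elements of the $n$-th factor lie in $W^8$.
\end{lemma}

\begin{proof}
Every infinite $I\subseteq\omega$ has an infinite subset $J$ such that
$W^2\cap H^I$ projects onto $H^J$. To see this, split $I$ into infinite
sets $I_0,I_1,\ldots$. Some $g_jW\cap H^I$ projects onto $H^{I_j}$, since
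otherwise the missing values would combine to an element outside all
$g_jW$. The quotients $x\inv y$ of elements of this set lie in
$W^2\cap H^I$, so $J=I_j$ works.

Apply this to $\omega$ to get $I$, and then to $I$ to get $J$. Let $n\in J$
and let $x,y$ lie in the $n$-th factor. Choose $x'\in W^2$ agreeing with
$x$ on $I$, and $y'\in W^2\cap H^I$ agreeing with $y$ on $J$. Then
$[x,y]=[x',y']\in W^8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(2)]
Let $\pi\colon G\to L$ be a homomorphism. Every homomorphism from
$\Aut(\Q,<)$ to a separable group is continuous \cite{RS}, so $\pi\rho$ is
continuous. It is in fact trivial. If $L$ has a basis of invariant
neighbourhoods, this is because $\Aut(\Q,<)$ has a dense conjugacy class.
If $L$ is locally compact, it is because $L$ acts freely on a compact space
\cite{Ve}, while every flow of $\Aut(\Q,<)$ has a fixed point \cite{Pe}.
So the kernel of $\pi$ contains a shift.

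Let $\Lambda$ be a finitely generated infinite simple left-orderable group
\cite{HL} and let $z\neq1$ be a commutator in $\Lambda$. Take
$\rho_1,\rho_2$ from Lemma~\ref{l:exist}(2). Let $V$ be a symmetric
identity neighbourhood in $L$. As $L$ is separable, Lemma~\ref{l:diag}
applies to $H=\Lambda\times\Lambda$ and
\[W=(\pi\rho_1)\inv(V)\times(\pi\rho_2)\inv(V).\]
So for some $n$ both $\pi\rho_1$ and $\pi\rho_2$ map the commutators of the
$n$-th factor into $V^8$.\\

\noindent{\bf Case 1.} $L$ has a basis of invariant neighbourhoods. If $V$
is invariant, then $\pi(a_n)\in V^{16}$ and Proposition~\ref{p:main} give
$\pi(G)\subseteq V^{16k(r)}$. Since $V$ can be arbitrarily small, $\pi$ is
trivial.\\

\noindent{\bf Case 2.} $L$ is locally compact. By the Gleason--Yamabe
theorem \cite{MZ}, we can take for $V$ an open subgroup which is an inverse
limit of Lie groups with finitely many components. Since $\Lambda$ is
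perfect, both $\pi\rho_i$ map the whole $n$-th factor into $V$. But every
homomorphism from $\Lambda$ to such a Lie group is trivial. Indeed, the
image lies in the identity component, and it is central there because
finitely generated linear groups are residually finite. So $\pi(a_n)=1$,
and $\pi$ is trivial by Proposition~\ref{p:main}.
\end{proof}

In the two final statements we no longer assume $\Aut(M)=\Aut(M)^\circ$.

\begin{corollary}
Let $M$ be $\omega$-categorical and G-compact, and let $w$ be a non-trivial
group word. Then every element of $\Aut(M)^\circ$ is a product of a bounded
number of values of $w$ and $w\inv$ in $\Aut(M)^\circ$. In particular
$\Aut(M)^\circ$ is uniformly perfect.
\end{corollary}

\begin{proof}
The quotient by the verbal subgroup contains no free group of rank $2$, so
it is trivial by Theorem~\ref{t:main}. Write one rich automorphism and one
shift as products of values of $w^{\pm1}$, and apply
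Proposition~\ref{p:main}.
\end{proof}

\begin{corollary}
Let $M$ be $\omega$-categorical and G-finite. Then every subgroup of
$\Aut(M)$ of finite index is open, and so is every subgroup of index less
than $2^{\aleph_0}$ with open normaliser. Every homomorphism from $\Aut(M)$
to a group $L$ as in Theorem~\ref{t:main} is continuous and has finite
image.
\end{corollary}

\begin{proof}
Let $H$ have index less than $2^{\aleph_0}$ and be normalised by the
pointwise stabiliser of a finite set $A$. By Theorem~\ref{t:main}, applied
to $M$ with constants for $A$, the group $H$ contains the open subgroup
$\Aut(M/A)^\circ$. A subgroup of finite index contains a normal one of
finite index. The last statement follows from Theorem~\ref{t:main}(2),
since $\Aut(M)^\circ$ is open and has finite index.
\end{proof}

\end{document}
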